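\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,geometry,enumerate}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathds{1}}
\newcommand{\Br}{\mathsf{Br}}
\newcommand{\Soo}{\mathsf{S}_\infty}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Capa}{\operatorname{Cap}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Concatenating local random matchings}
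\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We concatenate independent random matchings which, unlike uniform ones, have a geometry: they are the layers of a mirror model on a cylinder with cross-section $(\Z/W\Z)^{d-1}$ and $n$ parallel links per edge. For $d\geq3$ and $n$ large but fixed, we prove that the localisation length is of order $W^{d-1}$, and that on this scale the geometry disappears as $W\to\infty$. The number of transverse strings converges to a death process that depends only on a parity. In the odd case, the density profile of the infinite string converges to a Wright--Fisher diffusion. The proofs use an exact representation of exit probabilities by harmonic functions on a random Eulerian graph, together with a multiscale estimate on that graph.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection*{Uniform Brauer diagrams}
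A basis element of the Brauer algebra is a perfect matching of two columns of $N$ points, and such elements are multiplied by placing them side by side. Burghart and Th\'evenin \cite{BT} placed $t$ independent uniform matchings side by side and studied the resulting curves. These are \emph{closed loops}, \emph{slings}, which have both ends on the same side, and \emph{transverse strings}, which join the two sides. For fixed $N$ and $t\to\infty$ they found a dichotomy. If $N$ is even, no transverse string survives. If $N$ is odd, exactly one does, and it carries a proportion $\frac{2N+1}{3N}$ of the vertices.

Their model is solvable because a uniform matching has no geometry. The products of matchings that occur in statistical mechanics are local: a string can only be reconnected with strings that pass next to it. Two questions then arise. How long do the transverse strings survive when the cross-section is large? And does the uniform diagram describe what is seen on that scale? We answer both for a lattice model in dimension at least three.

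\subsection*{Local Brauer diagrams}
Let $\T=(\Z/W\Z)^{d-1}$. Replace every nearest-neighbour edge of the cylinder $\Z\times\T$ by a \emph{bundle} of $n$ parallel \emph{links}. At each site, pair the $D:=2dn$ incident links by a uniform perfect matching, independently of the other sites. Following the pairings decomposes the links into curves.

We call $\{t\}\times\T$ the $t$-th \emph{layer}. The $t$-th \emph{level} consists of the
\[
 N:=nW^{d-1}
\]
links between layers $t$ and $t+1$. Layer $t$ induces a random perfect matching on the union of levels $t-1$ and $t$, and these matchings are i.i.d. We write $\Br_W(t)$ for the concatenation of layers $1,\dots,t$, and $K(t)$ for its number of transverse strings. This number is non-increasing in $t$ and has the parity of $N$. For $d=1$ the construction gives the diagram of \cite{BT}.

\subsection*{Mirror models on cylinders}
This is a version with several lanes of the Lorentz mirror model of Ruijgrok and Cohen \cite{RC}. The curves are rays of light in a frozen random environment, and $K(t)$ is the conductance of the sample.

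For the planar model, Kozma and Sidoravicius \cite{KS} exploited the transverse string that parity forces on an odd cylinder. On an even cylinder of circumference $W$, Li \cite{Li} showed that rays are confined to distance $O(W^{10})$. Ryan \cite{Ryan} used the Brauer algebra to obtain the scale $p^{-2}$ when the mirror density $p$ is $O(1/W)$. In dimension $d\geq4$, Elboim, Gloria and Hern\'andez \cite{EGH} proved that a ray at small density $p$ is diffusive up to time $\exp(\log^2(1/p))$. The case $n=1$ of our model is the standard rule of Lefevere and Tasaki \cite{LT}, who proved two-sided Ohmic bounds for a hierarchical version of it. Mean-field statistics for long loops in three dimensions were predicted by Nahum et al.\ \cite{NCSOS}.

The theory of disordered wires suggests that the localisation length is proportional to the cross-section, and that the crossover from conduction to localisation is universal. For random band matrices, the sharp length follows from the work of Yau and Yin \cite{YY} and of Drogin \cite{Dro}, and the crossover is studied by Ghosal and Remy \cite{GR}. There the number of sites coupled to a given site diverges. Here the local rule is fixed and only the cross-section grows. We know of no published determination of the order of the localisation length, or of the crossover, for a mirror model in this regime.

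\subsection*{Structure of the paper}
Section~\ref{sec:results} states the results. Section~\ref{sec:flows} contains the exact identities, and Section~\ref{sec:dense} the multiscale estimate. Section~\ref{sec:ohm} derives Ohmic bounds for cylinders somewhat shorter than the localisation length. Section~\ref{sec:join} computes the probability that two given strings are joined, and Section~\ref{sec:limits} deduces the theorems.

\subsection*{Notation}
Asymptotic statements refer to $W\to\infty$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(W^{-A})$ for every $A$. The letters $c,C$ denote positive constants and $\Lambda$ a power of $\log W$. All three may change from line to line and may depend on $d$ and $n$, unless we say otherwise. Distances are taken in $\ell^\infty$, and two sites at distance $1$ are \emph{$*$-adjacent}. Throughout, $a:=1/1000$.

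\subsection*{Main mathematical tools}
Orient the strings at random and remember only which directed links they use. Given this Eulerian graph, the exit distribution of each string is exactly the harmonic measure of a Markov chain. This comes from the last-exit bijection behind the BEST theorem \cite{AEB}; see \cite{HLT} for a probabilistic account of that bijection. We then colour the strings red or blue, and predict the fate of a blue string from the harmonic function of the red ones.

For this to be useful, the red strings must leave only small holes. We prove that with binary trees of witnesses, a counting device borrowed from the study of random interlacements \cite{Rath}. The use of $\bE[1/(K+1)]$ as a resistance is taken from \cite{LT}.

\section{Main Results}\label{sec:results}

Let $(E_k)_{k\geq2}$ be independent exponential variables, $E_k$ having rate $\binom k2$. For $\iota\in\{0,1\}$ and $s>0$, let $\cK^\iota_s$ be the least integer $k\geq0$ of parity $\iota$ for which
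\[
 E_{k+2}+E_{k+4}+\dots\leq s .
\]
This process comes down from infinity and jumps from $k$ to $k-2$ at rate $\binom k2$. It is the block count of Kingman's coalescent \cite{Kin}, with annihilation in place of coalescence. Finally, put $\tau:=\min\{t:K(t)\leq1\}$.

\begin{theorem}\label{thm:cross}
For every $d\geq3$ there is $n_0$ such that the following holds for each fixed $n\geq n_0$. There are numbers $\xi=\xi_W$ with
\begin{equation}\label{eq:xi}
 cW^{d-1}\leq\xi_W\leq CW^{d-1}
\end{equation}
for all large $W$, such that, as $W\to\infty$ with $N$ of parity $\iota$,
\[
 \big(K(\lfloor s\xi\rfloor)\big)_{s>0}\to(\cK^\iota_s)_{s>0}
\]
in the sense of finite-dimensional distributions. Moreover, $\tau/\xi\to\sum_{j\geq1}E_{2j+\iota}$ in distribution and for all moments. In particular, $\bE[\tau]/\xi$ tends to $2\log2$ if $N$ is even and to $2-2\log2$ if $N$ is odd.
\end{theorem}

The second result takes the limits in the other order. It identifies $\xi$ as the localisation length.

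\begin{theorem}\label{thm:loc}
Let $d\geq3$ and $n\geq n_0$. The limit $\gamma_W:=\lim_{t\to\infty}-\frac1t\log\bP[\tau>t]$ exists. As $W\to\infty$, the product $\xi_W\gamma_W$ tends to $1$ along even $N$ and to $3$ along odd $N$.
\end{theorem}

If $N$ is odd, the string that remains transverse forever forms an infinite string $\Soo$ in the semi-infinite diagram. Let $V_t$ be the number of its links in level $t$. Let $\theta$ be the probability that a given link lies on an infinite curve in the same model on $\Z^d$; we will see that $\theta\geq1/4$. Let $(X_s)_{s\in\R}$ be the stationary Wright--Fisher diffusion on $[0,1]$ with generator
\[
 \mathcal L=2x(1-x)\,\partial_x^2+(2-3x)\,\partial_x .
\]
It is reversible, and its marginal law is $\mathrm{Beta}(1,\frac12)$.

\begin{theorem}\label{thm:profile}
Let $d\geq3$ and $n\geq n_0$. If $W\to\infty$ with $N$ odd, and $t/\xi\to\infty$, then
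\[
 \big(V_{t+\lfloor s\xi\rfloor}/N\big)_{s\in\R}\to(\theta X_s)_{s\in\R}
\]
in the sense of finite-dimensional distributions. In particular, $\bE[V_t]/N\to\frac23\theta$.
\end{theorem}

\begin{remark}
In the uniform diagram, two given strings out of $k$ are joined by the next layer with probability $1/(N+k-1)$. The limits above are therefore those of the uniform diagram as $N\to\infty$, where $\xi=N$ and $\theta=1$. The probabilities $\frac23$ and $\frac8{15}$ found in \cite{BT} for one and two slings to be absorbed by the transverse string are the first two moments of $X_0$. The lattice enters the limits only through $\xi$ and $\theta$.
\end{remark}

\begin{remark}[What is not proved]
The assumption $n\geq n_0$ is used only in Proposition~\ref{prop:bad}. We do not prove that proposition for $n=1$, and the argument does not cover $d=2$. The length $\xi_W$ is defined in \eqref{eq:param}; we do not show that $\xi_W/W^{d-1}$ converges.
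\end{remark}

\section{Networks, flows and last exits}\label{sec:flows}

\subsection*{Networks}
The first $t$ layers act on the later ones only through a partial matching of level $t$, in which two links are matched if they are the ends of a sling. We call any partial matching of a level a \emph{state}.

A \emph{network} of length $L$ consists of the layers $1,\dots,L$, whose sites we call \emph{nodes}, and of an arbitrary deterministic state at level $0$. Two links matched by the state are fused into one link between nodes of layer $1$. Every other link of level $0$, and every link of level $L$, ends in a \emph{pin} of its own. If $L\geq5W$, we also allow some links of level $2W$, at most one per bundle, to be \emph{cut} into two halves, each ending in a pin. The pins that are not at level $L$ are called \emph{legs}.

The matchings at the nodes decompose the network into \emph{strings}, which join two pins, and loops. With the empty state and no cuts, this is $\Br_W(L)$. We give each string a uniform orientation and a uniform colour, red or blue, all independently. Each pin will carry a deterministic \emph{label} in $\{0,1\}$.

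\subsection*{Flows}
A \emph{flow} $m$ is a finite directed multigraph on nodes and pins, together with some tokens placed on nodes. Each pin is incident to one link, and the out-degree $m_x\geq1$ of each node $x$ equals its in-degree plus its number of tokens. A pin is a \emph{source} if its link leaves it, and a \emph{sink} otherwise. The \emph{walkers} are the tokens and the sources, and the position of a source is the head of its link.

A \emph{routing} gives every walker a directed path to a sink, in such a way that each link is used exactly once. We only consider flows that have a routing. Let $h_m$ be the function that equals the label on each pin and satisfies
\[
 \sum_{\text{links }x\to y}\big(h_m(y)-h_m(x)\big)=0\qquad\text{at every node }x .
\]
At a node, it is the probability that the Markov chain following uniformly chosen outgoing links is absorbed at a sink labelled $1$.

The oriented strings of a network form a flow without tokens, and so do the red strings alone. The number of strings is half the number of pins, so all triples of matchings, orientations and colours are equally likely. Links outside the flow may be matched arbitrarily, since they can only form loops. This gives the following property.

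\begin{itemize}
\item[(U)] Given the flow of all strings and the colours of its sources, the strings form a uniform routing. Suppose we go on to reveal steps of walkers one at a time, choosing each time on the basis of what is already known, and we replace the revealed links by tokens at the current positions. Then what is left is a uniform routing of the remaining flow. Likewise, given the red flow, the red strings form a uniform routing of it.
\end{itemize}

\begin{lemma}\label{lem:exit}
Consider a uniform routing of a flow $m$.
\begin{enumerate}[(i)]
\item A walker at $y$ ends at a sink labelled $1$ with probability $h_m(y)$.
\item Divide the walkers into two groups, and let $m'$ be the random flow formed by the paths of the second group. For every node $y$ of $m$ there is a random directed path of $m$ from $y$ to a sink whose first vertex $y'$ that is a node of $m'$ or a sink satisfies $h_m(y)=\bE[h_{m'}(y')]$. Here $h_{m'}$ is taken equal to the label at all pins.
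\end{enumerate}
\end{lemma}

\begin{proof}
Fix an order of the walkers and run them one after the other. A routing then orders the outgoing links of each node by their time of use. The last links of the nodes form a forest directed towards the sinks, because the times increase along them.

Conversely, take orders whose last links form such a forest, and let each walker always use the next available link. By the degree condition no walker gets stuck. There are as many sinks as walkers, so all links into sinks are used. If some node had an unused outgoing link, its last link would be unused, and the head of that link would again have an unused outgoing link. Following the forest, we would reach an unused link into a sink. So the orders define a routing.

Each forest thus comes from $\prod_x(m_x-1)!$ routings, and the forest is uniform. By Wilson's algorithm for directed graphs \cite{Wil}, its path from $y$ is distributed as the loop-erasure of the Markov chain started at $y$. Hence that path ends at label $1$ with probability $h_m(y)$.

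The forest path from the position of the last walker stays on the trace of this walker and ends at its sink. Any walker can be run last, which proves (i).

For (ii), run the second group last and use the forest path from $y$. The paths of the first group determine $m'$ and $y'$. Given these paths, the second group forms a uniform routing of $m'$, and the forest on the nodes of $m'$ is the forest of this routing.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $m$ be a flow without tokens, and put $\cE=\sum_{x\to y}(h_m(y)-h_m(x))^2$. Let $Y$ be the number of paths of a uniform routing whose two ends have different labels. Then
\[
 \bE[Y]=\cE\qquad\text{and}\qquad\bP[Y\leq\cE/8]\leq e^{-\cE/8}.
\]
\end{lemma}

\begin{proof}
Write $h=h_m$ and $Y=Y_{01}+Y_{10}$, according to the labels at the start and at the end. We have
\[
 \cE=\sum_{x\to y}\big(h(y)^2-h(x)^2\big)-2\sum_{x\to y}h(x)\big(h(y)-h(x)\big).
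\]
The first sum telescopes to $Y_{01}-Y_{10}$. In the second only the sources contribute, and it equals $-\bE[Y_{10}]$ by Lemma~\ref{lem:exit}(i). This gives the mean.

For the tail we show that $\bE[2^{-Y_{01}}]\leq\exp(-\bE[Y_{01}]/2)$. Reveal, step by step, the paths of the walkers that start at label $0$. Let $h_i$ be the current conditional probability that walker $i$ ends at label $1$. It suffices to show that $\prod_i(1-h_i/2)$, taken over these walkers, is a supermartingale.

Let walker $1$ take a step from $x$. If $x$ has a single outgoing link, nothing changes. Otherwise the difference between the new and the old harmonic function is harmonic off $x$ and vanishes at the sinks. It therefore equals $zq$, where $z$ is a random number and $q(y)$ is the probability that the chain started at $y$ hits $x$. The function $q$ does not depend on the step taken. So $h_i$ changes by $zq_i$ for $i\neq1$, where $q_i\geq0$ is the value of $q$ at the position of walker $i$.

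The sum of the $h_i$ over \emph{all} walkers is constant. Hence $h_1$ changes by $-z\bar q$, where $\bar q=\sum_{i\neq1}q_i$, again over all walkers. We may assume $\bar q>0$, and then $\bE[z]=0$ because $h_1$ is a martingale. The new product is
\[
 \Phi(z)=u_1(z)\prod_{i\neq1}u_i(z),\qquad u_1=1-\tfrac12(h_1-z\bar q),\quad u_i=1-\tfrac12(h_i+zq_i).
\]
The set of $z$ for which all factors lie in $[\frac12,1]$ is an interval containing $0$ and all possible values. On it, $S:=\sum_{i\neq1}q_i/(2u_i)\leq\bar q$, and
\[
 \Phi''\leq\big(u_1S^2-\bar qS\big)\prod_{i\neq1}u_i\leq0 .
\]
Jensen's inequality gives the supermartingale property.

The same bound holds for $Y_{10}$. One of the two means is at least $\cE/2$, so $\bE[2^{-Y}]\leq e^{-\cE/4}$, and Markov's inequality concludes.
\end{proof}

\section{The holes of the red strings -- proofs}\label{sec:dense}

From now on, all networks have length $W\leq L\leq2W^{d-1-a}$. All estimates are uniform in the network.

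A node is \emph{good} if at most $n/2$ of its $D$ link ends lie on loops, and each of its $2d$ bundles contains an uncut red link. Otherwise it is \emph{bad}. We lift this partition periodically to $\Z^d$, and declare the sites with $x_1\leq0$ or $x_1>L$ good. A \emph{bad cluster} is a $*$-connected component of bad sites.

\begin{proposition}\label{prop:bad}
For $d\geq3$ there is $n_0$ such that, for $n\geq n_0$ and large $W$, every node $x$ is bad with probability at most $1/2$, and
\[
 \bP[x\text{ lies in a bad cluster of diameter at least }s]\leq C\exp(-s^{c}),\qquad 1\leq s\leq W .
\]
\end{proposition}

Taking $x$ in the middle of $\Br_W(W)$, and using that the links of a bundle are exchangeable, we obtain $\theta\geq1/4$.

For a function $f$ on nodes and pins, let $\cE_S(f)$ be the sum of its squared increments over all links that lie on strings. For a set $A$ of nodes, let $\Capa(A)$ be the minimum of $\cE_S(f)$ over all $f$ that equal $1$ on $A$ and $0$ on the pins. We first show that a set of large capacity is unlikely to be bad. We then show that a large bad cluster forces such a set to exist. In the next two lemmas, constants do not depend on $n$.

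\begin{lemma}\label{lem:prob}
For every $c_1\in(0,1)$ there is $c_2>0$ such that, for $n$ large enough and every set $A$ of nodes,
\[
 \bP\big[\text{all nodes of $A$ are bad and }\Capa(A)\geq c_1n|A|\big]\leq e^{-c_2n|A|}.
\]
\end{lemma}

\begin{proof}
Call a link end at $v\in A$ \emph{direct} if the curve leaving $v$ through it reaches a pin before it returns to $A$. Let $k_v$ be the number of direct ends at $v$. These numbers depend only on the matchings outside $A$.

Turn every link end at $A$ into a pin labelled $1$, give the old pins the label $0$, and orient the new strings at random. The new strings cover all links of the old ones, so the energy $\cE$ of their flow is at least $\Capa(A)$. By Lemma~\ref{lem:energy}, we may assume $\sum_vk_v\geq c_1n|A|/8$, at the cost of a probability $e^{-c_1n|A|/8}$. Since $k_v\leq2dn$, the set $A'=\{v\in A:k_v\geq c_1n/16\}$ then has at least $c|A|$ elements.

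Condition on the matchings outside $A$. If all of $A'$ is bad, then at least half of $A'$ violates the first condition of goodness, or at least half violates the second.

\emph{Too many ends on loops.} Let $\Gamma$ be the multigraph on $A$ whose edges are the pieces of curves leading from $A$ to $A$. The vertex $v$ has degree $D-k_v$ in it. The loops that meet $A$ form a set of edges of $\Gamma$ which is preserved by the matchings at $A$. A given set of edges with even degrees $(j_v)$ is preserved with probability
\[
 \prod_{v\in A}\binom{D/2}{j_v/2}\binom{D}{j_v}^{-1}\leq\prod_{v\in A}\binom D{j_v}^{-1/2}.
\]

To count such sets we use Finner's inequality \cite{Fin}: if every variable appears in exactly two of the functions $F_v\geq0$, then $\sum\prod_vF_v\leq\prod_v(\sum F_v^2)^{1/2}$, each inner sum running over the variables of $F_v$. Take as variables the indicators of the edges of $\Gamma$ that are not self-loops. Let $F_v$ be the number of ways to reach degree $j_v$ by adding self-loops at $v$. From $\binom pi^2\leq\binom{2p}{2i}$ and Vandermonde's identity we get $\sum F_v^2\leq\binom{D-k_v}{j_v}$.

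Hence the loops have degrees $(j_v)$ with probability at most $\prod_v(1-k_v/D)^{j_v/2}$. The probability that $j_v>n/2$ on half of $A'$ is therefore at most $(D+1)^{|A|}e^{-cn|A|}$.

\emph{A bundle without an uncut red link.} Call an end at $v$ \emph{tied} if it is direct, or matched at $v$ to a direct end. Let $v\in A'$, and reveal the partners of the ends of one bundle, one pair at a time. In each of the first $\lfloor c_1n/64\rfloor$ steps, the conditional probability of finding a tied end is bounded below. So every bundle at $v$ has at least $cn$ tied ends on uncut links, except with probability $Ce^{-cn}$, and this holds independently for different $v$.

Every tied end lies on a string, and a string contains at most four tied ends. Suppose that $j$ nodes have the property just stated, and that a specified bundle at each of them contains no uncut red link. Then $cnj/4$ given strings are blue, which has probability $2^{-cnj/4}$. A union bound over the nodes and bundles involved gives $C^{|A|}e^{-cn|A|}$.
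\end{proof}

\subsection*{Cubes and witnesses}
Let $M$ be a large integer, fixed below. The \emph{$k$-cubes} are the translates of $\{1,\dots,M^k\}^d$ by $M^k\Z^d$. Each has $M^d$ children, which are $(k-1)$-cubes. A $0$-cube is bad if its site is bad. For $k\geq1$, a $k$-cube is \emph{bad} if at least two of its children are bad, and good otherwise.

Let $k_*$ be the largest $k$ with $M^k\leq W/2$. A bad $k$-cube $Q$ is \emph{exposed} in either of the following cases:
\begin{itemize}
\item $k=k_*$, and all $k_*$-cubes with larger first coordinate are good;
\item $k<k_*$, all $k_*$-cubes are good, and so are all ancestors of $Q$ below level $k_*$.
\end{itemize}
A \emph{binary set} in a $0$-cube is the cube itself. A binary set in a $k$-cube is the union of binary sets in two different children. A $k$-cube contains at most $M^{2d2^k}$ binary sets, each with $2^k$ elements.

\begin{lemma}\label{lem:det}
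There are $M>2^{d+1}$ and $c_1>0$, depending only on $d$, such that for $n\geq6$ every exposed $k$-cube contains a binary set $A$ of bad nodes with $\Capa(A)\geq c_1n|A|$.
\end{lemma}

\begin{proof}
Let $f$ vanish on the pins. Lift it to $\{x_1\geq1\}$, with $f=0$ for $x_1>L$. For $U\subseteq\{x_1\geq1\}$, let $E(U)$ be the sum of $(f(x)-f(y))^2$ over the lattice edges in $U$ that have a good endpoint. The bundle of such an edge has at least $n/2-1$ uncut links on strings, unless both endpoints lie beyond $L$. All sets $U$ used below project injectively to the cylinder, so that
\[
 E(U)\leq E:=3\cE_S(f)/n .
\]

For a good $0$-cube $Q$, let $f_Q$ be the value of $f$. For a larger good cube, let $f_Q$ be the mean of $f_q$ over its good children $q$.

Let $Q,Q'$ be good $k$-cubes sharing a face. Their good children form a grid of size $2M\times M^{d-1}$ with at most two vertices removed. Grids of dimension $d\geq3$ are $3$-connected, so the removed vertices can be bypassed by paths of bounded length, and the Poincar\'e inequality holds with constant $CM^2$. Thus $(f_Q-f_{Q'})^2\leq CM^{2-d}\sum(f_q-f_{q'})^2$, the sum being over adjacent good children. By induction,
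\begin{equation}\label{eq:cubes}
 (f_Q-f_{Q'})^2\leq\varrho^k\,E(Q\cup Q'),\qquad\varrho=C_0M^{2-d},
\end{equation}
where $C_0\geq1$ depends only on $d$. Fix $M>2^{d+1}$ so large that $\varrho\leq1/4$ and $2C_0\leq M^{a/2}$. Constants may now depend on $M$.

Let $Q'$ be a good $k$-cube, and let $U$ be either $Q'$ or its union with an adjacent $k$-cube. If $q$ is joined to the good children of $Q'$ by a chain of good $(k-1)$-cubes in $U$, then \eqref{eq:cubes} gives
\begin{equation}\label{eq:child}
 (f_q-f_{Q'})^2\leq C\varrho^k\,E(U).
\end{equation}

\emph{Going up.} An exposed $k$-cube $Q$ has a good neighbour $Q'$: a sibling if $k<k_*$, and its right neighbour if $k=k_*$. Climb from $Q'$ through its ancestors to level $k_*$, and then move to the right until layer $L$ is passed. By \eqref{eq:cubes}, \eqref{eq:child} and Cauchy--Schwarz,
\begin{equation}\label{eq:up}
 2^{k/2}|f_{Q'}|\leq CE^{1/2}\Big(\sum_{j\geq k}(2\varrho)^{j/2}+\big((2\varrho)^{k_*}(2+LM^{-k_*})\big)^{1/2}\Big)\leq CE^{1/2}.
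\end{equation}
Here we used that $(2\varrho)^{k_*}LM^{-k_*}=(2C_0)^{k_*}LM^{-(d-1)k_*}\leq CW^{-a/2}$.

\emph{Going down.} Consider any bad $j$-cube $Q$, $j\geq1$, with a good neighbour $Q'$. Remove from the grid of children of $Q\cup Q'$ the bad child of $Q'$, if there is one. What remains is $2$-connected and contains at least two bad cubes. So the component of good cubes that contains the good children of $Q'$ is adjacent to two different bad children $q_1,q_2$ of $Q$. Choose neighbours $q_1',q_2'$ of them in this component. They satisfy \eqref{eq:child}, and we repeat the construction with the pairs $(q_i,q_i')$.

Starting from the exposed cube, this produces $2^{k-j}$ pairs at level $j$, and a binary set $A$ of bad nodes at level $0$. The bad cubes of one level are distinct, so the pairs of that level cover each edge a bounded number of times. For $x\in A$, write $f(x)$ as a telescoping sum along the good cubes of its ancestral pairs. Summing over $x$, and using Cauchy--Schwarz at each level together with \eqref{eq:up}, we get
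\[
 \sum_{x\in A}f(x)\leq C\sum_{j=0}^k2^j\big(2^{k-j}\varrho^jE\big)^{1/2}+2^k|f_{Q'}|\leq C\,2^{k/2}E^{1/2}.
\]
If $f=1$ on $A$, this says that $E\geq c2^k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bad}]
By the two lemmas, a given $k$-cube is exposed with probability at most $M^{2d2^k}e^{-c_2n2^k}$. This is at most $\exp(-2^{k+1})$ once $n\geq n_0$.

If some $k_*$-cube is bad, then a rightmost one is exposed. Up to periodicity there are polynomially many $k_*$-cubes, so all of them are good except with probability $\exp(-W^c)$. In that case every bad cube is exposed or has an exposed ancestor. Hence a given $k$-cube with $k\leq k_*$ is bad with probability at most $2\exp(-2^{k+1})+\exp(-W^c)$. For $k=0$ this is the first claim.

For the second, we check by induction that a $*$-path of bad sites with diameter $M^k-1$ meets a bad $k$-cube. In some coordinate the path takes $M^k$ consecutive values. Split these into $M$ intervals, and choose in every second interval a subpath of diameter $M^{k-1}-1$ whose coordinate stays in that interval. These subpaths meet at least $M/2>2^d$ different bad $(k-1)$-cubes. The path meets at most $2^d$ of the $k$-cubes, so one of them has two bad children.

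Now take the largest $k\leq k_*$ with $M^k-1\leq s$. If the cluster of $x$ has diameter at least $s$, then one of the $3^d$ $k$-cubes around $x$ is bad.
\end{proof}

\subsection*{Filling the holes}
Let $\cD$ be the event that all bad clusters have diameter at most a suitable power of $\log W$. By Proposition~\ref{prop:bad}, it holds w.o.p. On $\cD$, add to each bad cluster the sites that it separates from infinity, and call the maximal sets so obtained \emph{holes}. Let $\cU$ be the complement of the holes.

For a hole $H$, let $\partial H$ be the set of sites outside $H$ that are $*$-adjacent to $H$. By maximality, $\partial H\subseteq\cU$. Moreover $\partial H$ is connected in the nearest-neighbour graph, as is the exterior $*$-boundary of every finite $*$-connected set \cite{Tim}.

Let $h$ be the harmonic function of the red flow, and let $\cE$ be its energy as in Lemma~\ref{lem:energy}. We will use $h$ in two situations.
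\begin{itemize}
\item[(a)] The network is $\Br_W(L)$, with label $0$ on the left and $1$ on the right. We put $h=0$ for $x_1\leq0$ and $h=1$ for $x_1>L$.
\item[(b)] The network and the labels are arbitrary, $L\geq5W$, and we only look at the block $B=\{x:W/2\leq x_1\leq4W\}$.
\end{itemize}
In both, $h$ is defined on the relevant part of $\cU$. Every lattice edge there along which $h$ varies carries a red link.

We define two functions $\tilde h$ and $\zeta$. For $x\in\cU$, put $\tilde h(x)=h(x)$, and let $\zeta(x)$ be the sum of $|\nabla h|$ over the edges of $\cU$ at $x$. For $x$ in a hole $H$, let $\tilde h(x)$ be the mean of $h$ over $\partial H$, and let $\zeta(x)$ be the sum of $|\nabla h|$ over the edges in $\partial H$. We add $1$ to $\zeta(x)$ if $H$ contains an endpoint of a cut link. Off $\cD$, put $\tilde h=0$ and $\zeta=1$. For adjacent sites we then have
\begin{equation}\label{eq:grad}
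 |\tilde h(x)-\tilde h(y)|\leq\zeta(x)+\zeta(y).
\end{equation}

\begin{lemma}\label{lem:predict}
Let $\cG$ be a $\sigma$-field as in (U), in which only steps of blue walkers have been revealed. For a walker at a node $y$, in situation (a) or (b),
\[
 \Big|\bP[\text{the walker ends at label }1\mid\cG]-\bE[\tilde h(y)\mid\cG]\Big|\leq\bE[\zeta(y)\mid\cG].
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:exit} to the remaining flow, with the red walkers as the second group. The conditional probability equals $\bE[h(y')\mid\cG]$. It is therefore enough to show that $|h(y')-\tilde h(y)|\leq\zeta(y)$ always holds.

This is trivial if $\zeta(y)\geq1$. If $y\in\cU$, then $y$ is a red node and $y'=y$. Otherwise $y$ lies in a hole $H$ without cut links. Every way out of $H$ passes through $\partial H$, where it meets a red node or a pin. So $y'$ lies in $H$ or on $\partial H$. By the maximum principle, $h(y')$ is between the extreme values of $h$ on $\partial H$, and so is $\tilde h(y)$. These values differ by at most $\zeta(y)$, because $\partial H$ is connected.
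\end{proof}

\section{Ohmic bounds -- proofs}\label{sec:ohm}

\begin{proposition}\label{prop:ohm}
Let $W\leq L\leq2W^{d-1-a}$ and $g=W^{d-1}/L$. Then
\[
 \bE[K(L)]\leq Cg,\qquad\bE\Big[\frac1{K(L)+1}\Big]\leq\frac Cg,\qquad\text{and}\quad K(L)\geq g/\Lambda\ \text{ w.o.p.}
\]
\end{proposition}

\begin{proof}
We are in situation (a). Sums run over the sites and edges of $\{0,\dots,L+1\}\times\T$. For an edge $e$, put $w_e=2+\sum_{H:\,e\subseteq\partial H}|H|$. On $\cD$, Cauchy--Schwarz gives
\begin{equation}\label{eq:zeta}
 \sum_x\zeta(x)\leq\Big(\cE\sum_ew_e^2\Big)^{1/2}.
\end{equation}
A hole of diameter $s$ that is adjacent to $e$ comes from a bad cluster of diameter $s$ within distance $s+2$ of $e$. So Proposition~\ref{prop:bad} gives $\bE[w_e^2\one_\cD]\leq C$. Also $w_e\leq\Lambda$ on $\cD$.

\emph{Lower bounds.} On $\cD$, the function $\tilde h$ goes from $0$ to $1$ along each of the $W^{d-1}$ axial lines. Thus $W^{d-1}\leq2\sum_x\zeta(x)$ by \eqref{eq:grad}, and \eqref{eq:zeta} yields
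\[
 \frac1\cE\leq\frac{4}{W^{2d-2}}\sum_ew_e^2\qquad\text{on }\cD .
\]
Hence $\cE\geq g/\Lambda$ on $\cD$, and $\bE[\cE^{-1}\one_\cD]\leq C/g$. Given the red flow, Lemma~\ref{lem:energy} shows that $K(L)>\cE/8$ with probability at least $1-e^{-\cE/8}$. The second and third claims follow.

\emph{Upper bound.} Let $e$ be a link of some level, with left endpoint $x$ and right endpoint $y$. If $e$ lies on a string, let $\eta_e^+$ and $\eta_e^-$ be the labels reached by following this string from $e$ towards $y$ and towards $x$. Otherwise put $\eta^\pm_e=0$. The sum of $\eta_e^+-\eta_e^-$ over the links of any level is $K(L)$.

Let $R_e^+$ be the event that a blue string traverses $e$ towards $y$, and define $R_e^-$ similarly. Reveal the walker of a blue source until it traverses $e$, apply Lemma~\ref{lem:predict}, and sum over the sources. If the walker has arrived at a pin, the bound of that lemma is immediate. We obtain
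\[
 \bE[\eta_e^+]\leq4\bE\big[\one_{R_e^+}\tilde h(y)+\zeta(y)\big],\qquad
 \bE[\eta_e^-]\geq4\bE\big[\one_{R_e^-}\tilde h(x)-\zeta(x)\big].
\]
Reversing the blue string through $e$ is a measure-preserving bijection between $R_e^+$ and $R_e^-$, and it does not change $\tilde h$. With \eqref{eq:grad}, it follows that $\bE[\eta_e^+-\eta_e^-]\leq8\bE[\zeta(x)+\zeta(y)]$.

Now sum over the links of all levels. Since $\bE[\cE]=\bE[K(L)]/2$ by Lemma~\ref{lem:energy}, the bound \eqref{eq:zeta} gives
\[
 (L+1)\,\bE[K(L)]\leq C\big(\bE[K(L)]\,LW^{d-1}\big)^{1/2}+o(1),
\]
which implies the first claim.
\end{proof}

\section{Joining two legs -- proofs}\label{sec:join}

We now fix the parameters:
\begin{equation}\label{eq:param}
 \delta=\tfrac1{30},\qquad\ell=\lfloor W^{d-1-\delta}\rfloor,\qquad r=\bE\Big[\frac1{K(\ell)+1}\Big],\qquad\xi_W=\frac\ell r .
\end{equation}
By Proposition~\ref{prop:ohm} and Jensen's inequality, $cW^{-\delta}\leq r\leq CW^{-\delta}$. This proves \eqref{eq:xi}. We also put
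\[
 b=3W,\qquad T=\lfloor\sqrt W\rfloor,\qquad\eta=rW^{-\delta/3}.
\]

The next proposition says that $\ell$ layers join two given legs with probability about $r$, whatever the state is. The first $b$ layers are there to discard the legs that are joined immediately.

\begin{proposition}\label{prop:join}
Consider a network of length $b+\ell$ with $k\leq W^{2a}$ legs. Write $\alpha\sim\beta$ if the legs $\alpha\neq\beta$ are the two ends of a string, and let $\mu$ be the number of such pairs. Let $\cA$ be the set of legs whose string reaches level $b$. Then, uniformly in the network and in $\alpha\neq\beta$:
\begin{enumerate}[(i)]
\item $\bP[\alpha\in\cA,\ \alpha\sim\beta]=r\,\bP[\alpha,\beta\in\cA]+O(\eta)$;
\item $\bP[\alpha\in\cA,\ \alpha\sim\beta,\ \mu\geq2]\leq\Lambda r\,\bE[\mu]+O(k\eta)$;
\item if $\alpha$ is a half of a cut link, then the probability that $\alpha\sim\beta$ through a string making at least $T$ visits to nodes is at most $\Lambda r$.
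\end{enumerate}
\end{proposition}

\begin{proof}
Give $\beta$ the label $1$ and all other pins the label $0$. We are in situation (b).

\emph{Step 1: $\tilde h$ is nearly constant along every curve.} At most one string has different labels at its ends, so $\cE\leq1$ by Lemma~\ref{lem:energy}. On $\cD$ we therefore have $\sum_{x\in B}\zeta(x)^2\leq\Lambda k$. Let $\bar h$ be the mean of $\tilde h$ over $B$, and put $\chi=|\tilde h-\bar h|+\zeta$.

The sides of $B$ are all of order $W$. So the Sobolev--Poincar\'e inequality bounds the $\ell^{2d/(d-2)}(B)$ norm of $\tilde h-\bar h$ by $C$ times the $\ell^2$ norm of its gradient. Since $2d/(d-2)\leq6$, we get from \eqref{eq:grad} that $\|\chi\|_{\ell^6(B)}\leq\Lambda\sqrt k$ on $\cD$.

A curve visits each node at most $D$ times. By H\"older's inequality, on $\cD$, any piece $(x_t)$ of a curve with at most $T$ visits to nodes, all in $B$, satisfies
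\begin{equation}\label{eq:avg}
 \frac1T\sum_t\chi(x_t)\leq(D/T)^{1/6}\Lambda\sqrt k\leq W^{-1/13}=O(\eta).
\end{equation}

\emph{Step 2: walkers waiting at level $b$ are equivalent.} We allow a weight $F$. Either $F=1$, or $F$ is the indicator that a fixed third leg $\alpha'$ is joined to a leg other than $\alpha$ and $\beta$. Let $G$ be the event that $\alpha$ is a blue source, and in the second case that $\alpha'$ is one too.

Reveal the flow of all strings and the colours of its sources. If $\alpha'$ is present and is a blue source, reveal its whole path. Then run $\alpha$, if it is a blue source, and each blue source at level $b+\ell$, until it first traverses level $b$ or ends. Let $\cG$ be the resulting $\sigma-$field, and put $U=\bE[\bar h\mid\cG]$. Let $P$ be the number of walkers from level $b+\ell$ that have traversed level $b$ and now wait there.

A waiting walker stays in $B$ for its next $T$ steps and meets no pin. Apply Lemma~\ref{lem:predict} after $t$ further steps, average over $0\leq t<T$, and use \eqref{eq:avg}. For every waiting walker we get
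\begin{equation}\label{eq:same}
 \big|\bP[\text{it ends at }\beta\mid\cG]-U\big|\leq C\eta+C\,\bP[\cD^c\mid\cG].
\end{equation}
Compare the walker of $\alpha$ with the average of the $P$ walkers from level $b+\ell$. If $G'$ is the event that one of the latter ends at $\beta$, then
\begin{equation}\label{eq:compare}
 \bE\big[\one_GF\,\one\{\alpha\in\cA,\ P\geq1,\ \alpha\sim\beta\}\big]=\bE\Big[\one_GF\,\one\{\alpha\in\cA\}\frac{\one_{G'}}{P}\Big]+O(\eta).
\end{equation}

\emph{Step 3: averaging over colours and orientations.} Let $K'$ be the number of transverse strings of the diagram formed by layers $b+1,\dots,b+\ell$. It has the law of $K(\ell)$ and is independent of $\cA$. By Proposition~\ref{prop:ohm}, $K'\geq W^\delta/\Lambda$ w.o.p.

Condition on the matchings. Each of these $K'$ curves is the path of one of the $P$ walkers with probability $1/4$, and a string of the network accounts for at most two of them. Hoeffding's inequality gives, w.o.p.,
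\[
 P=\tfrac14(K'+1)\big(1+O(W^{-\delta/3})\big).
\]
On $\{F=1\}$ the event $G$ has a fixed conditional probability, namely $1/4$ or $1/16$. Write $\beta\to\infty$ if the string of $\beta$ ends at level $b+\ell$. This is necessary for $G'$. If it holds and $F=1$, the string of $\beta$ differs from those of $\alpha$ and $\alpha'$, so $G'$ has conditional probability $1/4$, independently of $G$. Therefore \eqref{eq:compare} becomes
\begin{equation}\label{eq:key}
 \bE\big[F\,\one\{\alpha\in\cA,\ \alpha\sim\beta\}\big]=\bE\Big[F\,\frac{\one\{\alpha\in\cA,\ \beta\to\infty\}}{K'+1}\Big]+O(\eta).
\end{equation}

\emph{Step 4: conclusion.} With $F=1$, the right-hand side of \eqref{eq:key} is at most $2r$. Exchanging the roles of the legs and summing, we see that $\beta$ belongs to $\cA$ without $\beta\to\infty$ with probability at most $2kr$. Also $1/(K'+1)\leq\Lambda r$ w.o.p. So we may replace $\beta\to\infty$ by $\beta\in\cA$ in \eqref{eq:key}, at a cost of $\Lambda kr^2=O(\eta)$. The independence of $K'$ and $\cA$ then gives (i).

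For (ii), use the second form of $F$, bound $1/(K'+1)$ by $\Lambda r$, and sum over $\alpha'$. The sum of the weights is at most $2\mu$.

For (iii), note that at most one walker ends at $\beta$. Averaging \eqref{eq:same} over the $P$ walkers therefore gives $\bE[\bar h]=\bE[U]\leq\Lambda r$. Now start afresh, and reveal only the first $t$ steps of $\alpha$, on the event that it is a blue source. For each $t<T$, Lemma~\ref{lem:predict} bounds the probability in (iii) by $4\bE[\bar h+\chi(x_t)]$. Here $x_t$ is the position of the walker, and the last term is omitted if the walker does not exist or has ended. These positions lie in $B$, so averaging over $t$ and using \eqref{eq:avg} finishes the proof.
\end{proof}

We iterate this estimate. Consider a state at level $0$ with $k$ legs and no cuts. Let $\Pi(t)$ be the set of pairs of legs that are joined by the first $t$ layers. Let $(\widehat\Pi_s)_{s\geq0}$ be the Markov chain that starts from $\Pi(b)$ and in which each pair of unmatched legs is joined at rate $1$.

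\begin{proposition}\label{prop:chain}
Fix $s_0$. The total variation distance between the laws of $\Pi(b+i\ell)$ and $\widehat\Pi_{ir}$ tends to $0$, uniformly in $0\leq i\leq s_0/r$ and in all states with $k\leq W^{2a}$ legs.
\end{proposition}

\begin{proof}
Let $Q$ be the Markov kernel that adds a single pair of unmatched legs, each pair having probability $r$, and otherwise does nothing. This makes sense because $k^2r\to0$. Put $\Pi_i=\Pi(b+i\ell)$, and let $\mu_i$ be the number of pairs joined by the layers $i\ell+1,\dots,b+(i+1)\ell$.

Condition on the first $i\ell$ layers, and apply Proposition~\ref{prop:join} to the next $b+\ell$. Let $f$ be a function with $|f|\leq1$. The difference $f(\Pi_{i+1})-f(\Pi_i)$ vanishes unless some pair of legs in $\cA$ is joined. By (ii), the case $\mu_i\geq2$ contributes at most $\Lambda k^2r\,\bE[\mu_i]+Ck^3\eta$ to its expectation.

By (i) and (ii), the probability that a given available pair lies in $\cA$ and is the only pair to be joined equals $r+O(\Lambda r\,\bE[\mu_i]+k\eta)$. In that case $\Pi_i=\Pi(i\ell)$. Finally, $Qf-f$ is bounded by $k^2r$, and it takes the same value at $\Pi(i\ell)$ and at $\Pi_i$ if $\mu_i=0$. Altogether,
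\[
 \big|\bE[f(\Pi_{i+1})]-\bE[Qf(\Pi_i)]\big|\leq Ck^3\eta+\Lambda k^2r\,\bE[\mu_i].
\]

Each pair is counted in at most two of the $\mu_i$, so $\sum_i\mu_i\leq k$. Apply the last bound to the functions $Q^{I-i-1}f$ and sum over $i<I\leq s_0/r$. This gives
\[
 \big|\bE[f(\Pi_I)]-\bE[Q^If(\Pi_0)]\big|\leq Cs_0k^3W^{-\delta/3}+\Lambda k^3r,
\]
which tends to $0$ because $6a<\delta/3$. The kernel $Q$ differs by $O(k^4r^2)$ in total variation from the kernel of $\widehat\Pi$ over time $r$. The sum of these errors is $O(s_0k^4r)$, which also tends to $0$.
\end{proof}

\section{The limit theorems -- proofs}\label{sec:limits}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Let $t_*=\lfloor W^{d-1-a}\rfloor$, so that $t_*+b=o(\xi)$. By Proposition~\ref{prop:ohm}, we have $K(t_*)\leq W^{2a}$ with probability tending to $1$, while $K(t_*+b)\to\infty$ in probability.

Apply Proposition~\ref{prop:chain} to the state at level $t_*$. The number of unmatched legs of $\widehat\Pi$ jumps from $k$ to $k-2$ at rate $\binom k2$, and it starts from a value that tends to infinity. Since $\xi=\ell/r$, it follows that $K(t_*+b+i\ell)\to\cK^\iota_s$ in distribution whenever $i\ell/\xi\to s>0$. By monotonicity, $K(t)\to\cK_s^\iota$ whenever $t/\xi\to s$.

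In particular $K(t)$ and $K(t+b)$ have the same limit law. As they are ordered and integer-valued, they coincide with probability tending to $1$. Restarting Proposition~\ref{prop:chain} at each of finitely many levels $\lfloor s\xi\rfloor$ now gives the convergence of finite-dimensional distributions. It also gives that of $\tau/\xi$, since $\{\tau>t\}=\{K(t)\geq2\}$.

A concatenation has no more transverse strings than either of its factors. Hence
\begin{equation}\label{eq:submult}
 \bP[\tau>t+t']\leq\bP[\tau>t]\,\bP[\tau>t'].
\end{equation}
So $\tau/\xi$ has exponential tails uniformly in large $W$, and its moments converge. The limiting means are $\sum_{j\geq1}\frac1{j(2j-1)}=2\log2$ and $\sum_{j\geq1}\frac1{j(2j+1)}=2-2\log2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Put $k=2+\iota$ and $\lambda=\binom k2$. By \eqref{eq:submult}, $\gamma_W$ exists and equals $\sup_t\big(-\frac1t\log\bP[\tau>t]\big)$. Taking $t=\lfloor s\xi\rfloor$, Theorem~\ref{thm:cross} gives
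\[
 \liminf_{W\to\infty}\xi\gamma_W\geq-\frac1s\log\bP[E_k+E_{k+2}+\dots>s].
\]
The right-hand side tends to $\lambda$ as $s\to\infty$.

For the converse, let $t_0=\lfloor\xi\rfloor$, and put
\[
 q_{-1}=\bP[K(t_0)=k],\qquad q_i=\bP[K(t_0)=K(t_0+b+i\ell)=k]\quad(i\geq0).
\]
By Theorem~\ref{thm:cross}, $q_0\geq q_{-1}/2>0$ for large $W$. With $k\leq3$ legs, at most one pair can be joined. Apply Proposition~\ref{prop:join}(i) to the state at level $t_0+i\ell$, on the event that $K(t_0)=K(t_0+i\ell)=k$. This event has probability at most $q_{i-1}$, so
\[
 q_{i+1}\geq(1-\lambda r)q_i-C\eta\,q_{i-1}.
\]
By induction, $q_i\geq q_{i-1}/2$ and $q_{i+1}\geq(1-\lambda r-2C\eta)q_i$ for all $i\geq0$. Since $\eta=o(r)$, we conclude that $\gamma_W\leq(\lambda+o(1))\,r/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
The variables are bounded, so it suffices to compute joint moments. Fix $s_1<\dots<s_p$ and positive integers $j_1,\dots,j_p$, and put $t_q=t+\lfloor s_q\xi\rfloor$. For each $q$, mark $j_q$ independent uniform links of level $t_q$. Then $\bE\big[\prod_q(V_{t_q}/N)^{j_q}\big]$ is the probability that all marked links lie on $\Soo$.

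We scan the layers from left to right. By Theorem~\ref{thm:cross} we may assume that $K(t_1-2W)=1$. The scan \emph{fails} if a marked link gets into a closed loop. Until then, let $J$ be the number of slings that contain marked links. We regard their ends and the end of the transverse string as the $2J+1$ legs of the current state. All marked links lie on $\Soo$ if and only if the scan never fails.

\emph{Between marked levels.} By Proposition~\ref{prop:chain}, in the limit each pair of legs is joined at rate $1$ on the scale $\xi$. There are $J(2J+1)$ pairs. Exactly $J$ of them consist of the two ends of a sling, and joining these makes the scan fail. Joining any of the other $2J^2$ pairs lowers $J$ by one.

\emph{Passing a marked level.} Consider the network of length $b+\ell$ that starts from the state at level $t_q-2W$, and cut the marked links of level $t_q$. With probability tending to $1$, these links are at mutual distance greater than $3T$.

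For each of them, consider the event that it lies on a loop with fewer than $T$ visits to sites. These events are independent of each other and of the state, and their probability tends to $1-\theta$. If one of them occurs, the scan fails. Otherwise, the string from each half of a cut link makes at least $T$ visits to nodes.

By Proposition~\ref{prop:join}(iii), with probability tending to $1$ no such string ends at a leg. The old legs are not joined to each other in these $o(\xi)$ layers either, by Proposition~\ref{prop:chain} applied from the previous marked level. So, in the limit, $J$ increases by $j_q$ with probability $\theta^{j_q}$, and otherwise the scan fails. We then restart Proposition~\ref{prop:chain} at level $t_q+W$. No pair is joined in the first $b$ layers after this level, since they belong to the network just considered.

\emph{Identification of the limit.} The joint moment thus converges to $\theta^{j_1+\dots+j_p}$ times the survival probability of the following chain. It jumps from $J$ to $J-1$ at rate $2J^2$, is killed at rate $J$, and is increased by $j_q$ at time $s_q$.

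After time $s_p$, it survives from the value $J$ with probability $\prod_{i=1}^J\frac{2i}{2i+1}$, which is $\bE[X_0^J]$. Moreover,
\[
 \mathcal Lx^J=2J^2\big(x^{J-1}-x^J\big)-Jx^J .
\]
Hence $\bE[X_s^j\mid X_0=x]$ is the expectation of $x^{J_s}$ for the chain started from $j$, counted as $0$ after killing. By reversibility, the same formula gives $\bE[X_0^j\mid X_s=x]$. Applying it successively on the intervals $[s_q,s_{q+1}]$ shows that the survival probability equals $\bE\big[\prod_qX_{s_q}^{j_q}\big]$.
\end{proof}

\end{document}
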